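\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\title{On Hilbert's fourth problem for areas in projective space.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\eps{\varepsilon}
\def\pt{\partial}
\def\ch{{\cal H}}\def\cm{{\cal M}}\def\cp{{\cal P}}
\def\cR{{\cal R}}\def\cg{{\cal G}}
\def\qed{ Q.E.D. }
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{im}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
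\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
Busemann's analogue of Hilbert's fourth problem asks for the
$k$-dimensional areas for which $k$-planes are minimal. For every $k$
and $n$ we construct all smooth $k$-densities on $\RR\PP^n$ with
extremal $k$-planes, and we determine which of them satisfy a Crofton
formula. All of them do if and only if $k=1$, $2$ or $n-1$. We also
show that after adding a multiple of the standard volume to any of
these densities, the $k$-planes minimize it in their homology class.
\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction.}
Hilbert's fourth problem asks for the metrics in which straight lines
are shortest. This paper treats the analogous problem for
$k$-dimensional areas, which goes back to Busemann \cite{busemann}.
We find all smooth areas on the projective space for which the
$k$-planes are extremal, and we characterize those which come from
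integral geometry. The answers are given in Theorems \ref{T:all},
\ref{T:crofton} and \ref{T:min}.

Let $V$ be a real vector space of dimension $n+1$, and let
$1\leq k\leq n-1$. We write $Gr_j(V)$ for the Grassmannian of
$j$-dimensional linear subspaces. A {\itshape $k$-plane} is a subspace
$\PP(E)\subset\PP(V)$ with $E\in Gr_{k+1}(V)$. We fix an auxiliary
Euclidean metric on $V$.

\begin{definition}
A {\itshape $k$-density} on a manifold is a smooth real function
$\phi(x,a)$ of a point $x$ and a non-zero decomposable tangent
$k$-vector $a$ at $x$, such that
$\phi(x,\lambda a)=|\lambda|\phi(x,a)$.
\end{definition}

A $k$-density can be integrated over a compact $k$-dimensional
submanifold $M$, or over a smooth singular $k$-chain $M$ modulo 2. We
denote the integral by $\phi(M)$. A smooth singular $k$-cycle modulo 2
in $\PP(V)$ will be called {\itshape essential} if it is not
homologous to zero.

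\begin{definition}
A $k$-density $\phi$ on $\PP(V)$ is called {\itshape projective} if
every $k$-plane is a critical point of the functional
$M\mapsto\phi(M)$. It is called {\itshape minimizing} if
$\phi(M)\geq\phi(P)$ for every essential cycle $M$ and every $k$-plane
$P$.
\end{definition}

Minimizing densities are projective. We denote by $\cp$ the linear
space of projective $k$-densities.

\begin{example}\label{Ex:crofton}
Let $\ch$ be the manifold of $(n-k)$-planes, and let $\cm$ be the
space of smooth signed measures on $\ch$. For $\mu\in\cm$ there is a
unique $k$-density $\Cr(\mu)$ satisfying the Crofton formula
$$\Cr(\mu)(M)=\int_\ch\#(M\cap H)\,d\mu(H).$$
Such densities are called {\itshape Crofton densities}, and they are
projective \cite{gelfand-smirnov}, \cite{af-gelfand}. The invariant
probability measure $dH$ gives the Riemannian $k$-volume, normalized
so that $k$-planes have volume 1. We denote it by $\vol$.
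\end{example}

For $k=1$ every projective density is a Crofton density. This is the
core of Pogorelov's solution of Hilbert's problem \cite{pogorelov};
see also \cite{szabo}. Gelfand and Smirnov \cite{gelfand-smirnov}
studied Crofton densities and their differential equations for general
$k$. \'Alvarez Paiva and Fernandes \cite{af-gelfand} proved that every
projective $(n-1)$-density is a Crofton density. They had earlier
found Crofton formulas for the Holmes-Thompson areas of projective
Finsler metrics \cite{af-finsler}, and Bernig \cite{bernig} related
these to valuations.

The proofs for $k=1$ and $k=n-1$ invert the cosine transform in every
tangent space. For $2\leq k\leq n-2$ this transform is neither
injective nor surjective \cite{goodey-howard},
\cite{alesker-bernstein}. Consequently there are translation invariant
densities on $\RR^n$ which have no Crofton formula, although all
$k$-planes are extremal for them. To our knowledge, in this range
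neither a construction of all projective densities nor a
characterization of Crofton densities was known.

\hfill

Let us describe the construction. Every $k$-dimensional tangent
subspace of $\PP(V)$ is tangent to exactly one $k$-plane. Hence a
$k$-density is a smooth family of smooth measures, one on each
$k$-plane. Equivalently, it is a section of a $GL(V)$-equivariant line
bundle over the manifold of flags $(x,E)$ with $x\in\PP(E)$,
$E\in Gr_{k+1}(V)$.

Let $F\in C^\infty(Gr_k(V))$. We will see that there is a unique
$k$-density $\phi_F$ such that
\begin{equation}\label{E:phi-F}
\phi_F(\PP(E))=0,\qquad
\int_{\PP(E)}\log\left|\frac{\eta_1}{\eta_2}\right|\,\phi_F
=F(\ker\eta_1)-F(\ker\eta_2)
\end{equation}
for all $E\in Gr_{k+1}(V)$ and all non-zero $\eta_1,\eta_2\in E^*$.
These conditions do not involve the metric, so the map
$F\mapsto\phi_F$ commutes with $GL(V)$.

\begin{theorem}\label{T:all}
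A $k$-density $\phi$ on $\PP(V)$ is projective if and only if
$$\phi=c\cdot\vol+\phi_F$$
for some $c\in\RR$ and $F\in C^\infty(Gr_k(V))$. The number $c$ is
unique, and $F$ is unique up to an additive constant.
\end{theorem}

\begin{remark}
The density $\phi_F$ is explicit. Expand the function
$u\mapsto F(E\cap u^\perp)$ on the unit sphere of $E$ into spherical
harmonics $F_{E,l}$ of degree $l$. Then on $\PP(E)$
\begin{equation}\label{E:explicit}
\phi_F=\sum_{l=2,4,\dots}\frac{F_{E,l}}{\lambda_l}\,\vol,\qquad
\lambda_l=(-1)^{\frac l2+1}\,
\frac{\Gamma(\frac{k+1}2)\,\Gamma(\frac l2)}{2\,\Gamma(\frac{l+k+1}2)}.
\end{equation}
\end{remark}

Next we characterize Crofton densities. For $x\in\PP(V)$ the function
$\phi_x:=\phi(x,\cdot)$ is a translation invariant density on
$T_x\PP(V)$. It assigns a number to every convex compact set of
dimension at most $k$ in this space.

\begin{definition}
A translation invariant $k$-density on a vector space is called
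{\itshape extendable} if this function of convex sets extends to a
continuous translation invariant valuation on all convex compact sets.
\end{definition}

By the theorem of Alesker and Bernstein, the extendable densities form
the range of the cosine transform; see Theorem \ref{T:AB} below. The
irreducible representations of $SO(V)$ in functions on $Gr_k(V)$ are
labelled by highest weights $m=(m_1,m_2,\dots)$ with even entries,
where $m_j=0$ for $j>\min\{k,n+1-k\}$. Let
$\cR\subset C^\infty(Gr_k(V))$ consist of the functions whose
components with $|m_3|\geq4$ vanish.

\begin{theorem}\label{T:crofton}
For a $k$-density $\phi$ on $\PP(V)$ the following are equivalent:

(a) $\phi$ is a Crofton density;

(b) $\phi$ is projective, and $\phi_x$ is extendable for every $x$;

(c) $\phi=c\cdot\vol+\phi_F$ with $c\in\RR$ and $F\in\cR$.

\noindent The map $\Cr\colon\cm\to\cp$ is bijective if $k=1$, $2$ or
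$n-1$. If $3\leq k\leq n-2$, its kernel and cokernel are infinite
dimensional.
\end{theorem}

\begin{remark}\label{R:crofton}
(1) The implication (a)$\Rightarrow$(b) is known; compare
\cite{akhiezer-kazarnovskii}, where densities lying pointwise in the
range of the cosine transform are called normal.

(2) Thus Pogorelov's theorem holds for two-dimensional areas on
$\RR\PP^n$ for every $n$, although it fails for them on $\RR^n$,
$n\geq4$. In particular a non-extendable 2-density never occurs as
$\phi_x$ for a projective density on $\RR\PP^n$.

(3) Extendability of smooth densities is preserved under uniform
limits. Hence for $F\notin\cR$ the density $c\cdot\vol+\phi_F$ is not
even a uniform limit of Crofton densities.
\end{remark}

The usual proof that planes minimize an area uses a Crofton formula
with a positive measure. The third result shows that minimality also
holds when there is no Crofton formula. Let $\|\phi\|$ denote the
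$C^3$-norm of the function $\phi/\vol$ on the flag manifold.

\begin{theorem}\label{T:min}
There is a constant $C=C(n)$ such that for every projective
$k$-density $\phi$, every $k$-plane $P$ and every essential cycle $M$
$$|\phi(M)-\phi(P)|\leq C\,\|\phi\|\,\big(\vol(M)-\vol(P)\big).$$
Consequently $c\cdot\vol+\phi_F$ is minimizing whenever
$c\geq C\|\phi_F\|$.
\end{theorem}

\begin{remark}
(1) So the minimizing densities form a convex cone in $\cp$ with
$\vol$ in its interior. In a $C^3$-neighbourhood of $\vol$ they are
exactly the densities of Theorem \ref{T:all}. We do not describe the
boundary of this cone.

(2) Let $3\leq k\leq n-2$. Take an $SO(V)$-finite $F\notin\cR$ and a
large $c$. We obtain a positive real analytic area on $\RR\PP^n$ which
is minimized by the $k$-planes and has no Crofton formula.

(3) Averaging over $SO(V)$ shows that every continuous minimizing
density is a uniform limit of smooth minimizing ones, hence of
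densities $c\cdot\vol+\phi_F$.

(4) The three theorems concern the whole projective space. For $\RR^n$
we prove an approximate version under a growth condition (Proposition
\ref{P:affine}). Smaller convex domains are not treated.
\end{remark}

The proof of Theorem \ref{T:crofton} follows a scheme which Alesker
\cite{alesker} used to decide when certain valuations on polytopes
extend by continuity. One writes the data without a metric, as
sections of a line bundle over a flag manifold, so that the condition
in question defines a closed $GL(V)$-invariant subspace. The Klain
imbedding and the cosine transform bound this subspace from above. The
image of an explicit equivariant map bounds it from below, and this
image is closed by the Casselman-Wallach theorem. The new ingredient
which makes the two bounds comparable here is the logarithmic
potential in (\ref{E:phi-F}).

\hfill

Section \ref{S:all} contains the proof of Theorem \ref{T:all}. Section
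\ref{S:crofton} reduces Theorem \ref{T:crofton} to a statement on
representations. Section \ref{S:min} proves Theorem \ref{T:min}, and
Section \ref{S:affine} deals with $\RR^n$. Known facts on
representations are collected in Section \ref{S:reminder}, and the
postponed statement is proved in Section \ref{S:rep}.

\section{Construction of projective densities.}\label{S:all}
Let $S\subset\RR^{k+1}$ be the unit sphere with the invariant
probability measure $dy$. On even functions consider the operator
\begin{equation}\label{E:log-sphere}
f\mapsto\Big[u\mapsto\int_S\log|u\cdot y|\,f(y)\,dy\Big].
\end{equation}
It multiplies constants by a negative number. It multiplies harmonics
of even degree $l\geq2$ by the number $\lambda_l$ from
(\ref{E:explicit}); this classical formula is the derivative at
$\alpha=0$ of the rank one case of (\ref{E:multipliers}). The numbers
$\lambda_l^{-1}$ grow polynomially. Hence (\ref{E:log-sphere}) is a
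topological automorphism of the space of smooth even functions, and it
commutes with $O(k+1)$.

For a $k$-density $\phi$ and subspaces $B\subset E$ of dimensions $k$
and $k+1$ define
$$U_\phi(B,E)=\int_{\PP(E)}\log\dist(x,B)\,\phi(dx),$$
where points of $\PP(V)$ are represented by unit vectors. For fixed
$E$ this is the operator (\ref{E:log-sphere}). Therefore
$\phi\mapsto U_\phi$ is a topological isomorphism of the space of
$k$-densities onto the space of smooth functions of $(B,E)$. Moreover
$\phi(\PP(E))=0$ if and only if $U_\phi(\cdot,E)$ has mean zero.

Conditions (\ref{E:phi-F}) now say that
\begin{equation}\label{E:splitting}
U_{\phi_F}(B,E)=F(B)+G(E),
\end{equation}
where $-G(E)$ is the mean of $F$ over $Gr_k(E)$. Thus $\phi_F$ exists,
is unique, depends continuously on $F$, and is given by
(\ref{E:explicit}). If $\phi_F=0$, then $F$ is constant on every
$Gr_k(E)$. Any two $k$-dimensional subspaces are joined by a chain in
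which neighbours lie in a common $E$, so $F$ is constant.

\hfill

Let us write the Euler-Lagrange equations in a symmetric form. Let
$X\colon\RR^{k+1}\to V$ be an injective linear map with columns
$X_0,\dots,X_k$. Define an even function $\Phi(X,\cdot)$ on $S$ by
$$\int_{\PP(\im X)}f\,\phi=\int_Sf([Xy])\,\Phi(X,y)\,dy.$$
Extend it to $y\in\RR^{k+1}\setminus\{0\}$ as a homogeneous function
of degree $-k-1$.

\begin{lemma}\label{L:EL}
The density $\phi$ is projective if and only if
$$\sum_{j=0}^k\frac{\pt^2\Phi}{\pt y_j\,\pt X_j}=0.$$
\end{lemma}
{\bf Proof.} Let $L(x,v_1,\dots,v_k)$ be the pull-back of $\phi$ to
$V\setminus\{0\}$. It has the form
$L=\ell(x,x\wedge v_1\wedge\dots\wedge v_k)$, where $\ell$ is
absolutely homogeneous of degrees $-k-1$ and $1$ in its two arguments.
Up to a constant factor,
$\Phi(X,y)=\ell(Xy,X_0\wedge\dots\wedge X_k)$. So for $y_0>0$
$$\Phi(X,y)=y_0^{-1}L(Xy,X_1,\dots,X_k).$$
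The sum in the lemma therefore equals
$$\sum_{j=0}^k\frac{\pt}{\pt y_j}\big(y_j\,y_0^{-1}L_x\big)
+y_0^{-1}\sum_{i=1}^k\frac{\pt}{\pt y_i}L_{v_i}.$$
The function $y_0^{-1}L_x$ has degree $-k-2$ in $y$, so the first term
is $-y_0^{-1}L_x$. At $y_0=1$ we obtain
$-L_x+\sum_i\pt_{y_i}L_{v_i}$. This is the Euler-Lagrange expression
of the parametrized plane $X_0+\sum_{i\geq1}y_iX_i$. The other values
of $y$ follow by homogeneity, parity and continuity. \qed

\begin{lemma}\label{L:divergence}
Let $Z$ be a smooth vector field on $\RR^{k+1}\setminus\{0\}$ whose
components are even and homogeneous of degree $-k-1$. Then $\dv Z=0$
if and only if
$$I(\eta):=\int_S\log|\eta\cdot y|\;\eta\cdot Z(y)\,dy$$
is a linear function of $\eta\neq0$.
\end{lemma}
{\bf Proof.} Put $f(y)=(\eta\cdot y)(\log|\eta\cdot y|-1)$. This
function is continuous, and its gradient $\eta\log|\eta\cdot y|$ is
locally integrable. We have
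$$r^kf(ry)Z(ry)=\big(f(y)+(\eta\cdot y)\log r\big)Z(y).$$
Apply the divergence theorem to $fZ$ on the shell $1\leq|y|\leq r$ and
differentiate at $r=1$. This gives
$$I(\eta)+\int_Sf\dv Z\,dy=\int_S(\eta\cdot y)(Z\cdot y)\,dy.$$
Hence $I$ is linear if and only if
$$J(\eta):=\int_S(\eta\cdot y)\log|\eta\cdot y|\,\dv Z(y)\,dy$$
is linear. This is the case if $\dv Z=0$.

Conversely, let $J$ be linear. Differentiating in $\eta_j$ we see that
the operator (\ref{E:log-sphere}) maps the even function $y_j\dv Z$ to
a constant. Then $y_j\dv Z$ is constant on $S$. It vanishes where
$y_j=0$, so $\dv Z=0$. \qed

\hfill

For $B\in Gr_k(V)$ let $Y_B\subset Gr_{k+1}(V)$ be the set of
subspaces containing $B$; it is a projective space of dimension $n-k$.
We identify $T_EGr_{k+1}(V)$ with $E^*\otimes V/E$. If $B=\ker\eta$
with $\eta\in E^*$, then $T_EY_B=\eta\otimes V/E$. For $k=n-1$ the
next lemma is a theorem of Michel \cite{michel}.

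\begin{lemma}\label{L:exact}
A smooth 1-form $\theta$ on $Gr_{k+1}(V)$ which is exact on every
$Y_B$ is exact.
\end{lemma}
{\bf Proof.} The assumption gives
\begin{equation}\label{E:alpha}
d\theta(\eta\otimes w,\eta\otimes w')=0.
\end{equation}
Let $\eta,\eta'\in E^*$ be independent and let $0\neq w\in V/E$. The
$(k+1)$-dimensional subspaces lying between $\ker\eta\cap\ker\eta'$
and $E+\RR w$ form a projective plane. Each of its lines is contained
in some $Y_B$, so $\theta$ has zero integral over it.

Lift $\theta$ from this plane to $S^2$. Then $d\theta$ is an odd
function times the area form. By Stokes' theorem this function has
zero integral over every hemisphere. An odd continuous function with
this property vanishes, by Funk's theorem (see \cite{groemer}, \S3.4).
Thus
\begin{equation}\label{E:beta}
d\theta(\eta\otimes w,\eta'\otimes w)=0.
\end{equation}

By polarizing (\ref{E:alpha}) and (\ref{E:beta}) we see that
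$d\theta(\eta\otimes w,\eta'\otimes w')$ changes sign when
$\eta,\eta'$ are interchanged, and also when $w,w'$ are interchanged.
So it is unchanged when both interchanges are made. As $d\theta$ is
alternating, $d\theta=0$. Since $n\geq2$, the fundamental group of
$Gr_{k+1}(V)$ is finite, and $\theta$ is exact. \qed

\hfill

{\bf Proof of Theorem \ref{T:all}.} If $\phi$ is projective, the
function $E\mapsto\phi(\PP(E))$ has zero derivative, so it equals a
constant $c$. The density $\vol$ is projective. It therefore suffices
to consider densities $\phi$ with $\phi(\PP(E))=0$ for all $E$, and to
show that the projective ones among them are exactly the $\phi_F$.
Uniqueness of $F$ was shown above.

For such a density put
$$u(X,\eta)=\int_S\log|\eta\cdot y|\,\Phi(X,y)\,dy.$$
The distance from $Xy$ to $X(\ker\eta)$ is $|\eta\cdot y|$ times a
factor independent of $y$. Since $\int_S\Phi\,dy=0$, we get
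\begin{equation}\label{E:u}
u(X,\eta)=U_\phi\big(X(\ker\eta),\im X\big)
+\int_S\log|Xy|\,\Phi(X,y)\,dy.
\end{equation}

Fix $w\in V$ and let $X^sy=Xy+s(\eta\cdot y)w$. The derivative of
$u(X^s,\eta)$ at $s=0$ is the integral $I(\eta)$ of Lemma
\ref{L:divergence} for the field
$Z_j=\langle\pt\Phi/\pt X_j,w\rangle$. By Lemmas \ref{L:EL} and
\ref{L:divergence}, $\phi$ is projective if and only if this
derivative is linear in $\eta$ for all $X$ and $w$.

The last term of (\ref{E:u}) is a function of $X$ alone, so its
derivative is always linear in $\eta$. Also $X^s(\ker\eta)$ does not
depend on $s$. For $0\neq\eta\in E^*$ and $w\in V/E$, let
$\theta_E(\eta,w)$ be the derivative of the function
$U_\phi(\ker\eta,\cdot)$ on $Y_{\ker\eta}$ in the direction
$\eta\otimes w$. It is linear in $w$. We have shown that $\phi$ is
projective if and only if every $\theta_E$ is bilinear. This means
that there is a smooth 1-form $\theta$ on $Gr_{k+1}(V)$ with
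\begin{equation}\label{E:theta}
\theta|_{Y_B}=d\,U_\phi(B,\cdot)\quad\mbox{for all }B\in Gr_k(V).
\end{equation}

For $\phi=\phi_F$ we can take $\theta=dG$, by (\ref{E:splitting}).
Conversely, if (\ref{E:theta}) holds, then $\theta=dG$ for some $G$ by
Lemma \ref{L:exact}. The function $U_\phi(B,E)-G(E)$ is constant on
each connected manifold $Y_B$, so it is a smooth function $F(B)$.
Hence $\phi=\phi_F$. \qed

\section{The case of Crofton densities.}\label{S:crofton}
We recall the pointwise form of the Crofton formula
\cite{gelfand-smirnov}, \cite{af-gelfand}. For $\mu=\rho\,dH$
\begin{equation}\label{E:pointwise}
\Cr(\mu)(x,a)=\kappa\int_{H\ni x}|pr_H(a)|\,\rho(H)\,d_xH.
\end{equation}
Here $pr_H$ is the orthogonal projection of $T_x\PP(V)$ onto
$(T_xH)^\perp$, $d_xH$ is the invariant probability measure on the
planes through $x$, and $\kappa>0$ is a constant. Thus $\Cr(\mu)_x$ is
the cosine transform of a smooth function.

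Let us introduce the space
$$\Xi:=\{\phi\in\cp\,|\ \phi_x\mbox{ is extendable for all }
x\in\PP(V)\}.$$

\begin{lemma}\label{L:Xi}
$\Xi$ is a closed $GL(V)$-invariant subspace of the space of
$k$-densities, and it contains all Crofton densities.
\end{lemma}
{\bf Proof.} The definition of $\Xi$ uses no metric, which gives the
invariance. The space $\cp$ is closed by Lemma \ref{L:EL}. By Theorem
\ref{T:AB} the extendable densities form a closed subspace, equal to
the range of the cosine transform. The last claim follows from Example
\ref{Ex:crofton} and (\ref{E:pointwise}). \qed

\hfill

Let us find the function $F$ of a Crofton density. Let
$\cm_0\subset\cm$ be the subspace of measures of total mass zero. For
$H\in\ch$ let $\xi_H\in\wedge^kV^*$ be the product of $k$ orthonormal
equations of $H$. For $B\in Gr_k(V)$ let $b$ be a generator of
$\wedge^kB$. Define
$$(\Lambda\mu)(B)=\int_\ch\log|\langle\xi_H,b\rangle|\,d\mu(H),
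\qquad\mu\in\cm_0.$$
This does not depend on the choice of $b$. For $|b|=1$ the kernel is
integrable and $SO(V)$-invariant, so $\Lambda\mu$ is smooth. A
different normalization of $\xi_H$ changes $\Lambda\mu$ by a constant.
Hence we obtain a continuous $GL(V)$-equivariant map
$$\Lambda\colon\cm_0\to C^\infty(Gr_k(V))/\RR.$$

\begin{lemma}\label{L:potential}
$\Cr(\mu)=\phi_{\Lambda\mu}$ for every $\mu\in\cm_0$.
\end{lemma}
{\bf Proof.} The restriction of $\Cr(\mu)$ to $\PP(E)$ is the image of
$\mu$ under the almost everywhere defined map $H\mapsto H\cap\PP(E)$.
In particular it has mass zero.

Fix a generator $e$ of $\wedge^{k+1}E$. The point $H\cap\PP(E)$ is
represented by the contraction $x_H$ of $e$ with $\xi_H$. For
$0\neq\eta\in E^*$ the contraction $b_\eta$ of $e$ with $\eta$
generates $\wedge^k\ker\eta$, and
$\eta(x_H)=\pm\langle\xi_H,b_\eta\rangle$. Therefore
$$\int_{\PP(E)}\log\left|\frac{\eta_1}{\eta_2}\right|\Cr(\mu)
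=\int_\ch\log\left|
\frac{\langle\xi_H,b_{\eta_1}\rangle}{\langle\xi_H,b_{\eta_2}\rangle}
\right|d\mu(H)
=\Lambda\mu(\ker\eta_1)-\Lambda\mu(\ker\eta_2).$$
This is (\ref{E:phi-F}). \qed

\hfill

The following statement is proved in Section \ref{S:rep}.

\begin{proposition}\label{P:rep}
(1) The image of $\Lambda$ is $\cR/\RR$. Its kernel consists of the
measures which have only components with $|m_3|\geq4$.

(2) If $\phi_F\in\Xi$, then $F\in\cR$.
\end{proposition}

{\bf Proof of Theorem \ref{T:crofton}.} Lemma \ref{L:Xi} gives
(a)$\Rightarrow$(b). Since $\vol\in\Xi$, Theorem \ref{T:all} and
Proposition \ref{P:rep}(2) give (b)$\Rightarrow$(c). Assume (c). By
Proposition \ref{P:rep}(1) there is $\mu\in\cm_0$ with $F=\Lambda\mu$
modulo constants. Then $\phi=\Cr(c\,dH+\mu)$ by Lemma
\ref{L:potential}, which proves (a).

By Theorem \ref{T:all} and Lemma \ref{L:potential}, the maps
$\Cr\colon\cm\to\cp$ and $\Lambda$ have the same kernel and isomorphic
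cokernels. Highest weights with $|m_3|\geq4$ occur if and only if
$\min\{k,n+1-k\}\geq3$, that is, $3\leq k\leq n-2$. In that case there
are infinitely many of them. \qed

\section{Proof of the minimizing property.}\label{S:min}
In this section $C$ denotes various constants depending only on $n$.
Let $M$ be an essential cycle. Almost every $H\in\ch$ meets $M$ in an
odd number of points, counted on the parametrizing simplices. Hence
$$e:=\vol(M)-1=\int_\ch\big(\#(M\cap H)-1\big)\,dH$$
is the integral of a non-negative function. This is the classical
proof that $\vol$ is minimizing. It also shows that
\begin{equation}\label{E:crofton-bound}
\Big|\Cr(\rho\,dH)(M)-\int_\ch\rho\,dH\Big|\leq e\cdot\sup|\rho|.
\end{equation}
We will show that $M$ is close to some $k$-plane, and that along this
plane every projective density agrees to first order with a Crofton
density.

\begin{lemma}\label{L:three}
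Let the unit vectors $x,y,z$ represent points of a non-contractible
closed curve of length at most $\pi(1+\eps)$ in a projective space
whose lines have length $\pi$. Then
$|x\wedge y\wedge z|^2\leq2\pi\eps$.
\end{lemma}
{\bf Proof.} We may assume that the dimension is at least 2. Lift the
curve to a path from $x$ to $-x$ on the sphere. After changing the
signs and the order of $y$ and $z$, the path passes through $y$ and
then through $z$. Let $a,b,c$ be the spherical distances $xy,yz,xz$.
Then $a+b+(\pi-c)\leq\pi(1+\eps)$. With $s=(a+b+c)/2$, the Gram
determinant of $x,y,z$ equals
$$4\sin s\,\sin(s-a)\sin(s-b)\sin(s-c)\leq4(s-c)\leq2\pi\eps.$$
\qed

\begin{lemma}\label{L:height}
There is $E\in Gr_{k+1}(V)$ such that
$\int_M\dist(x,E)^2\vol\leq Ce$.
\end{lemma}
{\bf Proof.} For almost every $(n-k+1)$-plane $L$, the section
$M\cap L$ is a finite union of piecewise smooth closed curves. By the
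Crofton formula in $L$, their total length is $\pi(1+e(L))$, where
$e(L)$ is the mean of $\#(M\cap H)-1$ over the hyperplanes $H$ of $L$.
The mean of $e(L)$ over all $L$ is $e$. Since the intersection numbers
are odd, one of the curves is non-contractible; call it $\gamma_L$. It
meets every hyperplane of $L$. So if $H\subset L$ meets $M$ only once,
the intersection point lies on $\gamma_L$.

Choose measurably a unit vector $x(H)$ representing a point of
$M\cap H$. Let $\xi_0,\dots,\xi_k,\eta_1,\dots,\eta_k$ be independent
uniformly distributed unit covectors. For $0\leq j\leq k$ and
$I\subset\{0,\dots,k\}$ with $|I|=k-j$, let $H_{j,I}$ be the plane
$$\eta_1=\dots=\eta_j=0,\qquad\xi_i=0\quad(i\in I).$$
For $j\geq1$ let $L_{j,I}$ be obtained by omitting the equation
$\eta_j=0$. Each of these planes is uniformly distributed. Therefore
the non-negative random variable
$$\eps:=\sum_{j\geq1,\,I}e(L_{j,I})
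+\sum_{j\geq0,\,I}\big(\#(M\cap H_{j,I})-1\big)$$
has expectation at most $Ce$.

Put $z_i=x(H_{0,\{0,\dots,k\}\setminus\{i\}})$. Then $\xi_l(z_i)=0$
for $l\neq i$, and $z_i$ is independent of $\xi_i$. So there is
$\delta=\delta(n)\in(0,1)$ such that the event
$$\cg=\{|\xi_i(z_i)|\geq(k+1)\delta\mbox{ for all }i\}$$
has probability at least $1/2$. On $\cg$ the vectors $z_i$ form a
basis of a subspace $E\in Gr_{k+1}(V)$. Expanding in this basis we get
\begin{equation}\label{E:nondegenerate}
\max_i|\xi_i(z)|\geq\delta|z|\quad\mbox{for all }z\in E.
\end{equation}

Let $d_j=\max_I\dist(x(H_{j,I}),E)$. We claim that
$d_j\leq C\sqrt\eps$ on $\cg$. We may assume $\eps<1$, so that every
$H_{j,I}$ meets $M$ once. As $d_0=0$, it suffices to prove that
\begin{equation}\label{E:induction}
d_j\leq C(\sqrt\eps+d_{j-1}).
\end{equation}
This is trivial if $d_{j-1}\geq\delta/4$, so assume the contrary. Fix
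$I$ with $|I|=k-j$. The points $x=x(H_{j,I})$ and
$y_i=x(H_{j-1,I\cup\{i\}})$, $i\notin I$, all lie on
$\gamma_{L_{j,I}}$.

Let $y$ be any one of the $y_i$. Applying (\ref{E:nondegenerate}) to
its projection on $E$, we find $i$ with $|\xi_i(y)|\geq\delta/2$. This
$i$ is not in $I$. Since $\xi_i(y_i)=0$, we have
$|y\wedge y_i|\geq\delta/2$. By Lemma \ref{L:three}, $x$ is within
$C\sqrt\eps$ of its projection on the span of $y$ and $y_i$. This
projection is a combination of $y$ and $y_i$ with coefficients of
absolute value at most $2/\delta$. This proves (\ref{E:induction}).

Thus $1_\cg\cdot\dist(x(H_{k,\emptyset}),E)^2$ has expectation at most
$Ce$. Now $\cg$ and $E$ depend only on the $\xi_i$, while
$H_{k,\emptyset}$ depends only on the $\eta_i$. So for some $E$ we
have $\int_\ch\dist(x(H),E)^2dH\leq Ce$. By the Crofton formula
$$\int_M\dist(x,E)^2\vol=\int_\ch\sum_{x\in M\cap H}\dist(x,E)^2\,dH
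\leq Ce+e.$$
\qed

\hfill

Let $p_E$ denote the orthogonal projection onto $E$. For
$T,E\in Gr_{k+1}(V)$ put
$$d(T,E)^2=\tr(p_{E^\perp}p_T)=\tfrac12\tr\big((p_T-p_E)^2\big).$$
For $x\in M$ let $\PP(T(x))$ be the $k$-plane tangent to $M$ at $x$.
It is defined almost everywhere with respect to $\vol$.

\begin{lemma}\label{L:tilt}
The subspace $E$ of Lemma \ref{L:height} satisfies
$\int_Md(T(x),E)^2\vol\leq Ce$.
\end{lemma}
{\bf Proof.} Let $g_s=\exp(s\,p_{E^\perp})\in GL(V)$. At the flag
$(x,T)$, the ratio $g_s^*\vol/\vol$ is the Jacobian of $g_s|_T$
divided by $|g_sx|^{k+1}$. Hence
$$\frac d{ds}\Big|_{s=0}g_s^*\vol
=\big(d(T,E)^2-(k+1)\dist(x,E)^2\big)\vol.$$
The map $\Cr$ commutes with $GL(V)$. So the left hand side is
$\Cr(\rho\,dH)$, where $\rho\,dH$ is the derivative of $g_s^*dH$. Here
$\int\rho\,dH=0$ and $\sup|\rho|\leq C$. Now apply
(\ref{E:crofton-bound}) and Lemma \ref{L:height}. \qed

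\begin{lemma}\label{L:jet}
Let $\phi\in\cp$ and $E\in Gr_{k+1}(V)$. There is
$\rho\in C^\infty(\ch)$ with $\sup|\rho|\leq C\|\phi\|$ such that the
density $\psi=\phi-\Cr(\rho\,dH)$ satisfies, at every flag $(x,T)$,
$$|\psi|\leq C\,\|\phi\|\,d(T,E)^2\,\vol.$$
\end{lemma}
{\bf Proof.} Let $P=\PP(E)$, with normal bundle $N$. A plane $H\in\ch$
transversal to $P$ meets it in one point $x$, and $T_xH$ is the graph
of a linear map $A\colon N_x\to T_xP$. This identifies an open subset
of $\ch$ with the total space of the bundle $Hom(N,TP)$.

For a linear map $p\colon T_xP\to N_x$, let $a_p$ be the $k$-vector of
the graph of $p$ lying over a unit $k$-vector of $T_xP$. Formula
(\ref{E:pointwise}) becomes
$$\Cr(\rho\,dH)(x,a_p)=\int|\det(1-Ap)|\,\rho(x,A)\,J(A)\,dA,$$
where $J$ is smooth, positive, and invariant under orthogonal
transformations of $N_x$ and $T_xP$. Fix a non-zero radial smooth
function $\beta(A)\geq0$ with compact support. Set
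$$\rho(x,A)=J(A)^{-1}\beta(A)
\big(\alpha_0(x)+\langle\alpha_1(x),A\rangle\big),$$
where $\alpha_0$ is a function on $P$ and $\alpha_1$ is a section of
$Hom(N,TP)$, and extend $\rho$ by zero. Then for small $p$
$$\Cr(\rho\,dH)(x,a_p)=c_0\alpha_0(x)-c_1\tr(\alpha_1(x)p)+O(|p|^2)$$
with constants $c_0,c_1>0$.

Choose $\alpha_0$ and $\alpha_1$ so that this agrees with
$\phi(x,a_p)$ up to $O(|p|^2)$. The $C^2$-norm of $\rho$ is then at
most $C\|\phi\|$. The same holds for $\psi/\vol$, because $\Cr$ is
bounded in the uniform norm and commutes with $SO(V)$.

Take affine coordinates $(y,u)$ in which $P=\{u=0\}$. On graphs,
$\psi$ is given by a Lagrangian $L(y,u,p)$. By construction $L$ and
$L_p$ vanish when $u=0$ and $p=0$. Since $\psi$ is projective, the
Euler-Lagrange equation $L_u=\sum_i\pt_{y_i}L_{p_i}$ shows that $L_u$
vanishes there too. Thus $\psi/\vol$ and its differential vanish on
the set of flags with $T=E$. Taylor's formula finishes the proof. \qed

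\hfill

{\bf Proof of Theorem \ref{T:min}.} Choose $E$ by Lemma
\ref{L:height}, and then $\rho$ and $\psi$ by Lemma \ref{L:jet}. Since
$\psi$ vanishes on $\PP(E)$ and all $k$-planes have the same
$\phi$-area, $\int\rho\,dH=\phi(P)$. By (\ref{E:crofton-bound}) and
Lemma \ref{L:tilt},
$$|\phi(M)-\phi(P)|\leq e\cdot\sup|\rho|+|\psi(M)|\leq C\|\phi\|\,e.$$
The last assertion follows by applying this to $\phi_F$. \qed

\section{The case of the affine space.}\label{S:affine}
Projective and Crofton densities on $\RR^n$ are defined as before,
using compactly supported variations and smooth measures on the affine
$(n-k)$-planes. A density $\phi(x,v_1\wedge\dots\wedge v_k)$ is
projective if and only if
\begin{equation}\label{E:affine-EL}
\frac{\pt\phi}{\pt x_\alpha}=\sum_{i,\beta}v_i^\beta\,
\frac{\pt^2\phi}{\pt x_\beta\,\pt v_i^\alpha},\qquad\alpha=1,\dots,n.
\end{equation}

\begin{proposition}\label{P:affine}
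Let $\phi$ be a projective $k$-density on $\RR^n$ such that
$|\phi(x,a)|\leq c\,e^{c|x|^2}|a|$ for some $c$.

(1) On every ball, $\phi$ is a uniform limit of finite sums of
densities $g^*f$, where $f$ is translation invariant and $g$ is a
projective transformation close to the identity.

(2) $\phi$ is a locally uniform limit of Crofton densities if and only
if every $\phi_x$ is extendable.
\end{proposition}
{\bf Proof.} Convolve $\phi$ in $x$ with a narrow Gaussian. The result
is entire in $x$ and satisfies (\ref{E:affine-EL}) in the sense of
distributions. So does each homogeneous term of its Taylor series in
$x$. Averaging these terms over $SO(n)$ against a smooth approximate
identity makes them smooth. Hence $\phi$ is a locally uniform limit of
projective densities which are polynomial in $x$. If all $\phi_x$ are
extendable, these polynomials have the same property by Theorem
\ref{T:AB}(c).

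We may therefore assume that $\phi$ is a homogeneous polynomial of
degree $j$ in $x$. The Lie derivative along the projective vector
field $x_\beta\,x$ is
$$D_\beta=x_\beta(x\cdot\pt_x+k)+\sum_iv_i^\beta\,x\cdot\pt_{v_i}.$$
Equation (\ref{E:affine-EL}) gives
$$\sum_\beta D_\beta\frac{\pt\phi}{\pt x_\beta}
=j(j-1+k)\phi+j\phi=j(j+k)\phi.$$
The densities $\pt\phi/\pt x_\beta$ are projective. By induction,
$\phi$ is a linear combination of terms
$D_{\beta_1}\cdots D_{\beta_j}f$, where $f$ is a $j$-th partial
derivative of $\phi$ and hence translation invariant. Replacing the
Lie derivatives by difference quotients we obtain (1).

If all $\phi_x$ are extendable, then each $f$ is a cosine transform,
so it is a Crofton density. The operators $D_\beta$ preserve Crofton
densities, since $\Cr$ commutes with projective vector fields. This
proves one direction of (2). The other follows from Theorem
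\ref{T:AB}, since condition (c) there is preserved under uniform
limits. \qed

\section{Reminder on representation theory.}\label{S:reminder}
Everything in this section is known. Spaces of functions are
complexified from now on; the maps we consider are real, so this loses
nothing.

Let $r=\min\{k,N-k\}$. The space $L^2(Gr_k(\RR^N))$ is a multiplicity
free sum of irreducible $SO(N)$-modules $\Gamma_m$. Their highest
weights $m$ are those with all entries even and $m_j=0$ for $j>r$
\cite{strichartz}. The entry $m_r$ may be negative if $N=2r$. The
expansion of a smooth function converges in the $C^\infty$-topology.

For $B,B'\in Gr_k(\RR^N)$ let $|\cos(B,B')|$ be the absolute value of
the scalar product of their unit $k$-vectors. For $\alpha>-1$ put
$$(T_\alpha f)(B)=\int_{Gr_k(\RR^N)}|\cos(B,B')|^\alpha f(B')\,dB'.$$
The operator $T_1$ is the cosine transform. We write
$(z)_l=z(z+1)\cdots(z+l-1)$.

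\begin{theorem}[\'Olafsson-Pasquale \cite{olafsson-pasquale}]
The operator $T_\alpha$ acts on $\Gamma_m$ by the scalar
\begin{equation}\label{E:multipliers}
c_m(\alpha)=c_0(\alpha)\prod_{j=1}^r(-1)^{m_j/2}\,
\frac{\left(\frac{1-j-\alpha}2\right)_{|m_j|/2}}
{\left(\frac{N+1-j+\alpha}2\right)_{|m_j|/2}},
\end{equation}
where $c_0(\alpha)=T_\alpha1>0$.
\end{theorem}

The Euclidean metric identifies translation invariant $k$-densities on
$\RR^N$ with functions on $Gr_k(\RR^N)$. Restricting an even
$k$-homogeneous continuous translation invariant valuation to
$k$-dimensional subspaces gives such a function; this is the Klain
imbedding \cite{klain}. A density is extendable precisely when it lies
in the image, because any extension may be replaced by its even
$k$-homogeneous component.

\begin{theorem}[Alesker-Bernstein \cite{alesker-bernstein}; see also
\cite{alesker}, Section 1]\label{T:AB}
For $f\in C^\infty(Gr_k(\RR^N))$ the following are equivalent:

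(a) $f$ is extendable;

(b) $f$ is the cosine transform of a smooth function;

(c) the components of $f$ with $|m_2|\geq4$ vanish.
\end{theorem}

We will use one consequence of the branching rule for the orthogonal
groups (\cite{goodman-wallach}, \S8.1). Let $n\geq5$. If the
$SO(n)$-module with highest weight $m'$ occurs in the $SO(n+1)$-module
with highest weight $m$, then
\begin{equation}\label{E:branching}
m'_2\geq|m_3|.
\end{equation}

\begin{theorem}[Casselman-Wallach \cite{casselman},
\cite{wallach}]\label{T:CW}
Consider a continuous morphism between smooth Fr\'echet
representations of moderate growth of a real reductive group. If the
target is admissible and of finite length, then the image is closed.
\end{theorem}

The space of smooth sections of a $GL(V)$-equivariant line bundle over
a Grassmannian is smooth, admissible, of moderate growth and of finite
length. So are its closed invariant subspaces and the quotients by
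them \cite{wallach}.

\section{Representations of $GL_{n+1}(\RR)$.}\label{S:rep}
It remains to prove Proposition \ref{P:rep}. Here $N=n+1$.

\hfill

{\bf Proof of Proposition \ref{P:rep}(1).} Identify $\ch$ with
$Gr_k(V)$ by taking orthogonal complements, and measures with
functions by means of $dH$. Then $\Lambda$ is the derivative of
$T_\alpha$ at $\alpha=0$. So it acts on $\Gamma_m$, $m\neq0$, by
$c_m'(0)$.

Let us examine (\ref{E:multipliers}) at $\alpha=0$. The denominators
do not vanish. The factor with $j=1$ has a simple zero, since
$m_1\geq2$. The factors with even $j$ do not vanish, since $(1-j)/2$
is not an integer. A factor with odd $j\geq3$ vanishes if and only if
$|m_j|\geq j+1$, and this happens for some such $j$ if and only if
$|m_3|\geq4$. Therefore
$$c_m'(0)\neq0\iff|m_3|\leq2.$$
This gives the kernel of $\Lambda$. It also shows that the image is a
dense subspace of $\cR/\RR$. Since $\Lambda$ commutes with $GL(V)$,
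the image is closed by Theorem \ref{T:CW}. \qed

\hfill

{\bf Proof of Proposition \ref{P:rep}(2).} Let $\phi_F\in\Xi$, and let
$F$ have a non-zero component in $\Gamma_m$ with $m_3\neq0$. In
particular $n\geq5$. The space $\Xi$ is closed and invariant, and the
map $F\mapsto\phi_F$ is continuous and equivariant. Hence
$\phi_f\in\Xi$ for all $f\in\Gamma_m$.

Fix $x\in\PP(V)$, and let $SO(n)$ be the stabilizer of a unit vector
representing $x$. Consider the $SO(n)$-equivariant map
$$\Gamma_m\to C^\infty\big(Gr_k(T_x\PP(V))\big),\qquad
f\mapsto(\phi_f)_x.$$
If it were zero, then by transitivity of $SO(V)$ on $\PP(V)$ all the
$\phi_f$ would vanish, contrary to Theorem \ref{T:all}. So its image
is non-zero, and it consists of extendable densities. By Theorem
\ref{T:AB}, $\Gamma_m$ contains an $SO(n)$-module whose highest weight
$m'$ satisfies $m_2'\leq2$. Now (\ref{E:branching}) gives
$|m_3|\leq2$. Thus $F\in\cR$. \qed

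\end{document}
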